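# Steady Flow through a Distorted Channel at Arbitrary Reynolds Number and Smith's Double-Deck Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leray's problem asks for a steady Navier–Stokes flow in a distorted channel that tends to Poiseuille flow at both ends. We solve it in the plane at every Reynolds number, for walls that are small in a scale-critical norm, with a smallness constant independent of the viscosity. At the critical height we prove that the flows converge to solutions of the nonlinear double-deck equations proposed by F. T. Smith in 1976–77. This justifies his theory of constricted channels, for small scaled amplitudes, over its whole range of lengths. We also prove his $Re^{1/7}$ law of upstream influence, with the exact constant.

## 1. Introduction

We study the steady Navier–Stokes equations in the channel $\Omega=\{(x,y): h_-(x)<y<1-h_+(x)\}$:

$$
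\begin{aligned}
&\mathbf u\cdot\nabla\mathbf u-\nu\Delta\mathbf u+\nabla p=0,\qquad \operatorname{div}\mathbf u=0\quad\text{in }\Omega,\\
&\mathbf u=0\ \text{ on }\partial\Omega,\qquad \int u_1\,dy=\tfrac16,\qquad \mathbf u-(U(y),0)\to0\ \text{ as }|x|\to\infty .
\end{aligned}\tag{1.1}
$$

Here $U(y)=y(1-y)$ is the Poiseuille profile. Any nonzero flux can be normalized in this way, and $1/\nu$ is then the Reynolds number.

Smith [S1, S2] considered, for small $\nu$, walls of the form

$$
h_\pm(x)=\delta F_\pm(x/L),\qquad \delta=(\nu L)^{1/3}.\tag{1.2}
$$

He predicted that the core of the flow is only displaced, by $-\delta A(x/L)$, while a nonlinear layer of thickness $\delta$ forms on each wall. Put $X=x/L$, with $z=y/\delta$ at the lower wall and $z=(1-y)/\delta$ at the upper wall. The two layers should solve

$$
\begin{aligned}
&u_\pm\partial_Xu_\pm+v_\pm\partial_zu_\pm-\partial_z^2u_\pm+P_\pm'=0,\qquad \partial_Xu_\pm+\partial_zv_\pm=0,\qquad z>F_\pm(X),\\
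&(u_\pm,v_\pm)|_{z=F_\pm}=0,\qquad \lim_{z\to\infty}(u_\pm-z)=\mp A,\qquad \lim_{|X|\to\infty}(u_\pm-z)=0 .
\end{aligned}\tag{1.3}
$$

They are coupled through the curvature of the core:

$$
P_+-P_-=\frac{\mu}{30}A'',\qquad \mu=\lim\,(\nu L^7)^{-1/3}\in[0,\infty].\tag{1.4}
$$

For $\mu=\infty$, relation (1.4) is to be read as $A=0$. The system (1.3)–(1.4) is the *double-deck* system.

### 1.1 Overview of the double deck

Problem (1.1) is a case of Leray's problem. Amick [A] solved it for small flux. Ladyzhenskaya and Solonnikov [LS] found flows of arbitrary flux, but identified their limits at infinity only when the flux is small.

Progress at large flux has mainly concerned the straight channel. Rabier [R], Sha, Wang and Xie [SWX1], and Galdi, Gazzola, Korobkov, Ren and Sperone [GGKRS] studied the linearization at Poiseuille flow. The last of these papers proves local uniqueness and structural stability for every flux. Jia, Song and Tao [JST] construct symmetric flows near Poiseuille flow by expansions in powers of $\nu^{1/3}$. To our knowledge, these works do not determine how large a wall distortion is admissible as $\nu\to0$, or describe the flow that it creates.

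Smith's theory gives a formal answer to both questions; see also [So]. It has three regimes.

- For $\nu^{1/2}\ll L\ll\nu^{-1/7}$ the core is not displaced, and the layers decouple.
- For $\nu^{-1/7}\ll L\ll\nu^{-1}$ the layers share a common pressure.
- For $L\sim\nu^{-1/7}$ they interact, and the wall is felt a distance $\nu^{-1/7}$ *upstream*.

The corresponding decay rates were studied numerically by Wilson [W] and by Bramley and Dennis [BD]. For the related steady triple-deck system, Iyer and Maekawa [IM] proved local rigidity of Couette flow, and Dong, Wang, Wu and Zhang [DWWZ] constructed solutions over a rough wall. We know of no previous rigorous derivation of (1.3)–(1.4) from (1.1).

### 1.2 Main results

Write $\hat f(\xi)=\frac1{2\pi}\int e^{-ix\xi}f\,dx$ and $I_j=\{2^j\le|\xi|<2^{j+1}\}$, and set

$$
[g]=\sum_{j\in\mathbb Z}2^{j/2}\|g\|_{L^2(I_j)},\qquad \kappa=(|\xi|/\nu)^{1/3},\qquad k=1+\kappa+|\xi| .
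$$

For $h=(h_-,h_+)$ with $\hat h\in L^1$, define

$$
\|h\|_\nu=[k\hat h]\simeq\|h\|_{\dot B^{1/2}_{2,1}}+\nu^{-1/3}\|h\|_{\dot B^{5/6}_{2,1}}+\|h\|_{\dot B^{3/2}_{2,1}} .
$$

We look for flows whose streamlines are graphs $y=\eta+\zeta(x,\eta)$, $0\le\eta\le1$. At the point $(x,\eta+\zeta)$ we write

$$
\mathbf u=\frac{U(\eta)}{1+\zeta_\eta}\,(1,\zeta_x),\qquad \partial_yu_1-\partial_xu_2=U'(\eta)+w(x,\eta).\tag{1.5}
$$

**Theorem 1.1.** *There are universal constants $c_0,r_0,C>0$ with the following property. For every $\nu>0$ and every $h$ with $\|h\|_\nu\le c_0$, problem (1.1) has a solution $\mathbf u\in C(\overline\Omega)\cap H^1_{loc}(\overline\Omega)\cap C^\infty(\Omega)$ of the form (1.5), and*

$$
\sup\big(|\zeta|+|\nabla\zeta|+|w|\big)\le C\|h\|_\nu\le\tfrac12 .\tag{1.6}
$$

*It is the only solution of this form with $\|(w,\zeta)\|_{\mathcal X}\le r_0$, where $\mathcal X$ is defined in (2.6). If $h\in C_0^\infty$, then $\mathbf u-(U,0)\in H^1(\Omega)$.*

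For $h=aF(x/L)$ with a fixed smooth profile $F$, the condition reads $a\le c_F\min\{1,(\nu L)^{1/3},L\}$. It therefore reaches Smith's height (1.2).

**Theorem 1.2.** *There is $c_1>0$ such that the following holds. Let $F_\pm\in C_0^\infty(\mathbb R)$ satisfy $[|\xi|^{1/3}\hat F]\le c_1$. Let $\nu\to0$ and $L$ vary so that*

$$
\nu L\to0,\qquad \nu L^{-2}\to0,\qquad (\nu L^7)^{-1/3}\to\mu\in[0,\infty].
$$

*Then (1.3)–(1.4) has a smooth solution, depending only on $F$ and $\mu$, such that the flows of Theorem 1.1 in the channels (1.2) satisfy*

$$
\delta^{-1}u_1(LX,\delta z)\to u_-(X,z),\qquad \delta^{-1}u_1(LX,1-\delta z)\to u_+(X,z)
$$

*locally uniformly on $\{z\ge F_\mp\}$ respectively. In the same sense the vorticity converges to $\partial_zu_-$ and $-\partial_zu_+$. In the core, $\delta^{-1}\zeta(LX,\eta)\to-A(X)$ locally uniformly on $\mathbb R\times(0,1)$.*

The normal modes $e^{\lambda x}\phi(y)$ of the linearization at Poiseuille flow solve

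$$
\nu(\partial_y^2+\lambda^2)^2\phi=\lambda\big(U(\partial_y^2+\lambda^2)\phi+2\phi\big),\qquad \phi=\phi'=0\ \text{ at }y=0,1 .\tag{1.7}
$$

Let $\sigma_\nu$ be the infimum of $\operatorname{Re}\lambda$ over the eigenvalues with $\operatorname{Re}\lambda\ge0$. This is the slowest rate of decay in the upstream direction. Put

$$
\theta=-3\,\mathrm{Ai}'(0)>0,\qquad \lambda_*=(60\theta)^{3/7}\approx5.19 .
$$

**Theorem 1.3.** (i) *As $\nu\to0$, $\sigma_\nu=(\lambda_*+o(1))\,\nu^{1/7}$.*

(ii) *In Theorem 1.2 let $L=\nu^{-1/7}$ and $F=\alpha F^0$, with $F^0$ supported in $X\ge0$. Then, as $\alpha\to0$ and uniformly in $X<0$,*

$$
A(X)=\frac{3\lambda_*\alpha}{14}\,e^{\lambda_*X}\int_0^\infty e^{-\lambda_*s}\,(F^0_+-F^0_-)(s)\,ds+O(\alpha^2).
$$

**Remark 1.4.** (i) Take $L=1$ and $F\ne0$ in Theorem 1.2. The limit of $w$ is then nonzero, so the power $\nu^{-1/3}$ in (1.6) cannot be lowered.

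(ii) All flows constructed here are attached. We do not treat the larger scaled amplitudes at which separation is expected, and we do not solve Leray's problem for walls of arbitrary size.

The proofs rest on three points.

**(1) Transport by the displacement.** The vertical velocity induced by the core grows linearly in $z$ and is not a perturbation of the layer operator. For the triple deck, [IM] removes it by a change of the vertical variable that depends on the unknown displacement. We use the streamlines themselves as coordinate lines, following von Mises and Dubreil-Jacotin, and label them by their Poiseuille height. This flattens the walls and removes vertical transport altogether.

**(2) One estimate at all frequencies.** At frequency $\xi$ the wall layer has thickness $1/k$. Proposition 3.2 is sharp in $k$, and covers the lubrication, boundary-layer and Stokes ranges at once. Its first multiplier is the quotient of Guo and Iyer [GI]; a nonlinear version of this multiplier appears in [SWX2]. Here the quotient is the unknown $\zeta$ itself.

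**(3) Ellipticity of order $7/3$ for $A$.** In the limit system we eliminate the layers with the Airy function and obtain an elliptic equation for $A$. This technique is taken from [IM], where the order is $4/3$. The symbol that results is Smith's dispersion relation.

Section 2 contains the functional inequalities and Section 3 the linear theory. The three theorems are proved in Sections 4–6. Two computations are left to the appendices.

## 2. Preliminaries

Constants $C$ are universal unless they carry a subscript.

### 2.1 Basic inequalities

Let $\|\cdot\|$ be the norm of $L^2(0,1)$, and let $|f|_\partial^2=|f(0)|^2+|f(1)|^2$. For $f\in H^1(0,1)$ and $m\ge1$,

$$\|f\|_\infty^2\le C\big(m^{-1}\|f'\|^2+m\|f\|^2\big),\tag{2.1}$$

$$\|f\|^2\le6\|\sqrt Uf\|^2+2\|\sqrt Uf\|\,\|\sqrt Uf'\|,\tag{2.2}$$

$$m^2\|f\|^2\le C\big(\|f'\|^2+m^3\|\sqrt Uf\|^2\big).\tag{2.3}$$

The first is Sobolev's inequality. The second follows from $(UU')'=1-6U$ by integration by parts. For the third, split the interval at $U=t/m$ with $t$ small, and use (2.1) on $\{U<t/m\}$.

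### 2.2 Properties of the classes $\mathcal B_i$

We work in two settings.

- The *strip*: $\eta\in(0,1)$, with $U$ and $k$ as above.
- The *half-plane*: $Y\in(0,\infty)$, with $U$ replaced by $Y$ and $k$ by $K=|\xi|^{1/3}$.

With $\rho=1+kU$, put

$$
|f|_0=\|f\|,\qquad |f|_1=\|f'\|+k\|f\|,\qquad |f|_2=\|\rho f'\|+k\|\rho f\| .
$$

Inequality (2.1), which holds for all $m>0$ on the half-line, gives

$$
\|f\|_\infty\le Ck^{-1/2}|f|_1,\qquad \|\rho f\|_\infty\le Ck^{-1/2}|f|_2 .\tag{2.4}
$$

For functions of two variables, define

$$
\|f\|_{\mathcal B_i}=\big[k^{-1/2}|\hat f|_i\big],\qquad \|f\|_{\mathcal B_i^\infty}=\operatorname*{ess\,sup}_\xi|\hat f|_i .
$$

**Lemma 2.1.** *In both settings, for $a,b\ge0$, we have $\|a\|_{L^1}\le C[a]$ and $[k^{-1/2}(a*b)]\le C[a]\,[k^{-1/2}b]$.*

The proof is in Appendix A. By (2.4), elements of $\mathcal B_1$ are bounded and continuous. By the Riemann–Lebesgue lemma they tend to zero uniformly as $|x|\to\infty$.

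**Lemma 2.2.** *In both settings,*

$$
\begin{aligned}
&\|fg\|_{\mathcal B_0}\le C\|f\|_{\mathcal B_1}\|g\|_{\mathcal B_0},&&\|fg\|_{\mathcal B_2}\le C\|f\|_{\mathcal B_2}\|g\|_{\mathcal B_2},\\
&\|fg\|_{\mathcal B_0^\infty}\le C\|f\|_{\mathcal B_1}\|g\|_{\mathcal B_0^\infty},&&\|fg\|_{\mathcal B_2^\infty}\le C\big(\|f\|_{\mathcal B_2}\|g\|_{\mathcal B_2^\infty}+\|f\|_{\mathcal B_2^\infty}\|g\|_{\mathcal B_2}\big).
\end{aligned}
$$

*Proof.* The bounds in $\mathcal B_0$ and $\mathcal B_0^\infty$ follow from $\|\widehat{fg}\|\le\|\hat f\|_\infty*\|\hat g\|$, (2.4) and Lemma 2.1.

For the others, let $\xi=\xi_1+\xi_2$ with $|\xi_1|\ge|\xi_2|$, so that $k(\xi)\le2k(\xi_1)$. Evaluating $\rho$ and $|\hat f|_2$ at $\xi_1$, we have

$$
|\hat f(\xi_1)\hat g(\xi_2)|_2\le C\big(|\hat f(\xi_1)|_2\,\|\hat g(\xi_2)\|_\infty+\|\rho\hat f(\xi_1)\|_\infty\,\|\hat g'(\xi_2)\|\big).
$$

By (2.4) and symmetry,

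$$
|\widehat{fg}|_2\le C\Big(|\hat f|_2*\big(k^{-1/2}|\hat g|_2\big)+\big(k^{-1/2}|\hat f|_2\big)*|\hat g|_2\Big).\tag{2.5}
$$

Now apply Lemma 2.1. ∎

In the strip we set

$$
\|(w,\zeta)\|_{\mathcal X}=\|w\|_{\mathcal B_1}+\|\nabla\zeta\|_{\mathcal B_2},\tag{2.6}
$$

and we define $\mathcal X^\infty$ in the same way from the $\mathcal B_i^\infty$. For fixed $\nu$, the weight $2^{j/2}k^{-1/2}$ is bounded below for $j\ge0$. Hence $(w,\zeta)\in\mathcal X$ implies that $\nabla w$ and $\nabla^2\zeta$ are in $L^2_{loc}(\mathbb R\times[0,1])$.

## 3. Reduction system

### 3.1 Streamline coordinates

From now on $\nabla$, $\operatorname{div}$ and $\Delta$ refer to the variables $(x,\eta)$. Put $J=1+\zeta_\eta$ and

$$
M=\begin{pmatrix}J&-\zeta_x\\-\zeta_x&(1+\zeta_x^2)/J\end{pmatrix},\qquad b=\Big(\frac{\zeta_x}{J},\ \frac12-\frac{1+\zeta_x^2}{2J^2}\Big).
$$

**Proposition 3.1.** *Let $(w,\zeta)\in\mathcal X$ with $|\nabla\zeta|\le\frac12$, $\zeta(\cdot,0)=h_-$ and $\zeta(\cdot,1)=-h_+$. Then (1.5) holds and defines a solution of (1.1) if and only if, with $W=U'+w$,*

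$$
U\partial_xw=\nu\operatorname{div}(M\nabla W),\qquad Uw+\operatorname{div}(U^2b)=0 .\tag{3.1}
$$

The proof is in Appendix B. Since $U''=-2$, we can write (3.1) as

$$
U\partial_xw-\nu\Delta(w+2\zeta)=\nu\operatorname{div}G,\qquad Uw+\operatorname{div}\big(U^2(\nabla\zeta-N)\big)=0,\tag{3.2}
$$

where

$$
G=(M-I)\nabla w-2J^{-1}|\nabla\zeta|^2e_2,\qquad N=\nabla\zeta-b .\tag{3.3}
$$

Both $G$ and $N$ vanish to second order at $(w,\zeta)=0$.

### 3.2 Estimate of $w$ and $\zeta$

Fix $\xi\ne0$. We regard (3.2) as a linear system on $(0,1)$, with $\nabla=(i\xi,\partial_\eta)$ and with $G$ and $N$ given.

**Proposition 3.2.** *For $G\in L^2$, $N\in H^1$ and $h\in\mathbb C^2$, the system (3.2) with $\zeta(0)=h_-$ and $\zeta(1)=-h_+$ has a unique solution $(w,\zeta)\in H^1\times H^2$. It satisfies*

$$
S:=|w|_1+|\nabla\zeta|_2\le C\big(D+k^{3/2}|h|\big),\qquad D:=\|G\|+|N|_2 .\tag{3.4}
$$

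*Proof.* The function $\zeta_h=h_-(1-\eta)e^{-k\eta}-h_+\eta e^{-k(1-\eta)}$ satisfies $|\nabla\zeta_h|_2\le Ck^{3/2}|h|$. Subtracting it from $\zeta$ replaces $G$ by $G+2\nabla\zeta_h$ and $N$ by $N-\nabla\zeta_h$. So we may assume $h=0$.

For the estimate we may also assume $D\le S$. We write $R$ for any quantity $CS^\gamma D^{1-\gamma}$ with a universal $\gamma<1$, which may change from line to line. It suffices to prove $S\le R$. Let $s=\operatorname{sgn}\xi$ and $b=\nabla\zeta-N$.

*Step 1: the multiplier $\zeta$.* The second equation of (3.2) says that

$$
w=-U\Delta\zeta-2U'\zeta'+w_N,\qquad w_N=U\operatorname{div}N+2U'N_2,\qquad \|w_N\|\le CD/k .\tag{3.5}
$$

The function $U\operatorname{div}b=-w-2U'b_2$ is in $H^1$, and $\operatorname{div}b$ is in $L^2$. So this function vanishes at the endpoints:

$$
w=-2U'(\zeta'-N_2)\quad\text{at }\eta=0,1 .\tag{3.6}
$$

Test the first equation of (3.2) with $\bar\zeta/\nu$. We use $\int Uw\bar\zeta=\int U^2b\cdot\overline{\nabla\zeta}$ and $\int\nabla w\cdot\overline{\nabla\zeta}=w\bar\zeta'\big|_0^1-\int w\overline{\Delta\zeta}$. Inserting (3.5) and (3.6) gives

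$$
is\kappa^3\|U\nabla\zeta\|^2+\|\sqrt U\Delta\zeta\|^2+2|\zeta'|_\partial^2+2\|\nabla\zeta\|^2+2\int U'\zeta'\,\overline{\Delta\zeta}=\mathcal E,\tag{3.7}
$$

$$
\mathcal E=is\kappa^3\int U^2N\cdot\overline{\nabla\zeta}-\int G\cdot\overline{\nabla\zeta}-2U'N_2\bar\zeta'\Big|_0^1+\int w_N\overline{\Delta\zeta}.
$$

Each term of $\mathcal E$ is at most $CSD/k$, by (2.4), (3.5) and $\|\Delta\zeta\|\le S$. Integration by parts gives

$$
2\operatorname{Re}\int U'\zeta'\overline{\Delta\zeta}=-|\zeta'|_\partial^2+2\|\zeta'\|^2-2\xi^2\|\zeta\|^2,
$$

$$
\|\sqrt U\Delta\zeta\|^2=\int U\big(|\zeta''|^2+2\xi^2|\zeta'|^2+\xi^4|\zeta|^2\big)+2\xi^2\|\zeta\|^2 .
$$

The real part of (3.7) therefore yields

$$
E:=\|\sqrt U\nabla\zeta'\|^2+\|\nabla\zeta\|^2+|\zeta'|_\partial^2\le CSD/k .
$$

Apply (2.2) to $\nabla\zeta$, and use $\|\sqrt U\nabla\zeta\|^2\le\|U\nabla\zeta\|\|\nabla\zeta\|\le k^{-3}S^2$. This gives $\|\nabla\zeta\|^2\le Ck^{-3/2}SE^{1/2}$. Combining these bounds with (3.6) and with the imaginary part of (3.7), we obtain

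$$
k\|\nabla\zeta\|+k^{1/2}|w|_\partial+k^{1/2}\kappa^{3/2}\|U\nabla\zeta\|\le R .\tag{3.8}
$$

*Step 2: the vorticity.* Let $\ell=w(0)(1-\eta)e^{-k\eta}+w(1)\eta e^{-k(1-\eta)}$. By (3.8), $|\ell|_2\le R$. Testing the first equation with $\tilde w=w-\ell\in H_0^1$ gives

$$
is\kappa^3\|\sqrt U\tilde w\|^2+\|\nabla\tilde w\|^2=-is\kappa^3\int U\ell\,\overline{\tilde w}-\int(\nabla\ell+2\nabla\zeta+G)\cdot\overline{\nabla\tilde w}.
$$

The right side is at most $RS$ in modulus. Poincaré's inequality, together with (2.3) when $\kappa\ge1$, gives $|\tilde w|_1\le R$. Hence $|w|_1\le R$.

*Step 3: recovery of $\zeta$.* Testing the second equation with $\bar\zeta$ gives $|\xi|\|U\nabla\zeta\|\le\|w\|+|\xi|\|UN\|$. So $k|\xi|\|U\nabla\zeta\|\le R$. One of $1$, $\kappa$, $|\xi|$ is at least $k/3$, so this bound and (3.8) imply $k^2\|U\nabla\zeta\|\le R$. Then (3.5) gives $k\|U\zeta''\|\le R$.

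Only $\|\zeta''\|$ remains. On $(0,\frac12)$ the second equation integrates to

$$
b_2(\eta)=-\int_0^1\frac{t(1-t\eta)}{(1-\eta)^2}\,w(t\eta)\,dt-\frac{i\xi}{U(\eta)^2}\int_0^\eta U^2b_1 .\tag{3.9}
$$

Apply Minkowski's inequality to the first term and Hardy's inequality to the second, and argue in the same way on $(\frac12,1)$. This gives

$$
\|b_2'\|\le C\big(\|w\|_{H^1}+|\xi|\|b_1\|\big)\le R .
$$

Thus $\|\zeta''\|\le R$, and $S\le R$.

*Step 4: existence.* Given $w\in H^1$, solve the second equation by the Lax–Milgram lemma in $\{\zeta:U\zeta,\,U\zeta'\in L^2\}$, with natural boundary conditions. This space embeds in $L^2$ by Hardy's inequality. Formula (3.9) then shows that $\zeta\in H^2$, with continuous dependence on $(w,N)$.

For $N=0$, the map

$$
w\mapsto\big(i\xi Uw-\nu\Delta(w+2\zeta),\ \zeta(0),\ \zeta(1)\big)
$$

from $H^1$ to $H^{-1}\times\mathbb C^2$ is a compact perturbation of $w\mapsto(-\nu w'',0,0)$. So it has index zero. It is injective by (3.4), and therefore bijective. ∎

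### 3.3 Elliptic equation for $A$

The linear double-deck problem, posed on $Y>0$ with $\lambda=i\xi$, is

$$
\begin{aligned}
&\lambda Yw_\pm-w_\pm''=G_\pm',\qquad Yw_\pm+(Y^2b_\pm)'=0,\qquad b_\pm=Z_\pm'-N_\pm,\\
&Z_\pm(0)=F_\pm,\qquad Z_\pm(\infty)=\pm A,\qquad \Pi_+-\Pi_-=\tfrac{\mu}{30}\lambda^3A .
\end{aligned}\tag{3.10}
$$

Here $\Pi_\pm=\lambda Y^2b_\pm+w_\pm'+G_\pm$, which is constant in $Y$ by the first line. For $\mu=\infty$ the last relation means $A=0$. With the principal branch, put

$$
d_\mu(\lambda)=2\theta-\tfrac{\mu}{30}\lambda^{7/3}.
$$

**Proposition 3.3.** *For $\xi\ne0$ and $\mu\in[0,\infty]$, problem (3.10) has a unique solution of finite half-plane norm. It satisfies*

$$
|w_\pm|_1+|Z_\pm'|_2+K^{3/2}|A|\le C\big(\|G\|+|N|_2+K^{3/2}|F|\big).\tag{3.11}
$$

*If $G=N=0$ and $\mu<\infty$, then*

$$
d_\mu(\lambda)A=\theta\,(F_+-F_-).\tag{3.12}
$$

*Relation (3.12) also holds for smooth solutions with bounded $Z_\pm$ whenever $\operatorname{Re}\lambda\ge0$ and $\lambda\neq0$.*

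*Proof.* Rescaling $Y$ and $Z$ by $K$ reduces the estimate to $|\xi|=1$, with $\mu$ replaced by $\mu|\xi|^{7/3}$. We omit the subscripts $\pm$ where possible.

The Lax–Milgram lemma gives a solution $w^0$ of the first equation with $w^0(0)=0$ and $\|w^0\|_{H^1}\le C\|G\|$. Then

$$
w=w^0+c\,\mathrm{Ai}(\lambda^{1/3}Y),\qquad b(Y)=-\int_0^1t\,w(tY)\,dt .
$$

Let $b^0$ and $\Pi^0$ be the parts of $b$ and $\Pi$ coming from $(w^0,G)$. Minkowski's inequality gives $\|b^0\|_{H^1}\le C\|G\|$. Taking the $L^2(0,1)$ norm in the definition of $\Pi^0$ gives $|\Pi^0|\le C\|G\|$. The same definition on $(1,\infty)$ then bounds $\|Yb^0\|$. Since $Y(b^0)'=-w^0-2b^0$, we conclude that $|b^0|_2\le C\|G\|$.

The part of $b$ coming from the Airy term has norm $|\cdot|_2$ at most $C|c|$. Its integral is $-c/(3\lambda^{1/3})$, because $\int_0^\infty\mathrm{Ai}=\frac13$. This term contributes $c\lambda^{1/3}\mathrm{Ai}'(0)$ to $\Pi$. Eliminating $c$, we find

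$$
\Pi_\pm=\theta\lambda^{2/3}(\pm A-F_\pm)+O\big(\|G\|+|N|_2\big),
$$

and hence

$$
d_\mu(\lambda)A=\theta(F_+-F_-)+O\big(\|G\|+|N|_2\big).
$$

Since $-(i\xi)^{7/3}=|\xi|^{7/3}e^{\pm i\pi/6}$, we have $\operatorname{Re}d_\mu(i\xi)\ge2\theta$. This determines and bounds $A$, and then $c_\pm$. When $\mu=\infty$ the value $A=0$ is given, and the same bounds follow.

Finally let $\operatorname{Re}\lambda\ge0$ and $G=N=0$. Then $w=-(YZ)''$, so boundedness of $Z$ excludes the growing Airy solution. The same computation gives (3.12). ∎

## 4. Proof of Theorem 1.1

Apply Proposition 3.2 at each frequency. The solution operator depends continuously on $\xi\neq0$, and it preserves real-valued data. We obtain

$$
\|(w,\zeta)\|_{\mathcal X}\le C\big(\|h\|_\nu+\|G\|_{\mathcal B_0}+\|N\|_{\mathcal B_2}\big),
$$

and the analogous bound in $\mathcal X^\infty$, with $\sup_\xi k^{3/2}|\hat h|$ in place of $\|h\|_\nu$.

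Expand (3.3) in power series in $\nabla\zeta$ and apply Lemma 2.2. On the ball of radius $r\le r_0$ in $\mathcal X$, the map $(w,\zeta)\mapsto(G,N)\in\mathcal B_0\times\mathcal B_2$ has Lipschitz constant at most $Cr$. On the same ball,

$$
\|G\|_{\mathcal B_0^\infty}+\|N\|_{\mathcal B_2^\infty}\le Cr\,\|(w,\zeta)\|_{\mathcal X^\infty}.
$$

Choose $r_0$, and then $c_0$, small. The contraction principle gives a unique solution of (3.2)–(3.3) in the ball of radius $r_0$. Running the Picard iteration in both norms gives

$$
\|(w,\zeta)\|_{\mathcal X}\le C\|h\|_\nu,\qquad \|(w,\zeta)\|_{\mathcal X^\infty}\le C\sup_\xi k^{3/2}|\hat h| .\tag{4.1}
$$

Estimate (1.6) follows from (2.4) and $\zeta=h_-+\int_0^\eta\zeta_\eta$. Proposition 3.1 gives the solution of (1.1) and the uniqueness statement.

If $h\in C_0^\infty$, the second bound in (4.1) controls the low frequencies in $L^2$. Then $\zeta\in H^2(\mathbb R\times(0,1))$, and so $\mathbf u-(U,0)\in H^1(\Omega)$. ∎

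The contraction also works for complex $h$, so the solution map is holomorphic and bounded on the ball $\|h\|_\nu<c_0$. It commutes with translations. For $\|h\|_\nu\le c_0/2$, Cauchy's estimates and the chain rule therefore give

$$
\|(L\partial_x)^j(w,\zeta)\|_{\mathcal X}\le C\Big(j,\ \max_{i\le j}\|(L\partial_x)^ih\|_\nu\Big).\tag{4.2}
$$

## 5. Proof of Theorem 1.2

Take a sequence of parameters, indexed by $n$. Put $\varepsilon=\delta/L\to0$ and $\mu_n=1/(\delta L^2)\to\mu$. For $0\le Y\le1/(2\delta)$, define

$$
(w^n_-,Z^n_-)=\big(w,\delta^{-1}\zeta\big)(LX,\delta Y),\qquad (w^n_+,Z^n_+)=-\big(w,\delta^{-1}\zeta\big)(LX,1-\delta Y).
$$

The weights and the gradient become

$$
U_n=Y(1-\delta Y),\qquad K_n=\delta+|\xi|^{1/3}+\varepsilon|\xi|,\qquad \nabla_\varepsilon=(\varepsilon\partial_X,\partial_Y).
$$

**Step 1: bounds.** We have $\|h\|_\nu\simeq[K_n\hat F]$, and $[K_n\hat F]\to[K\hat F]$. So Theorem 1.1 applies for large $n$ if $c_1$ is small. Let

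$$
S_n(\xi)=\sum_\pm\Big(|\hat w^n_\pm|_1+\big|\widehat{\nabla_\varepsilon Z^n_\pm}\big|_2\Big),
$$

computed with the weights $U_n$ and $K_n$. Rescaling (4.1) and (4.2) gives

$$
[K_n^{-1/2}S_n]\le C[K_n\hat F],\qquad \sup_\xi S_n\le C_F,\qquad \int(1+|\xi|)^jS_n\,d\xi\le C_{F,j}.\tag{5.1}
$$

Since $K_n\ge|\xi|^{1/3}$, we also have $\int K_n^{-2}S_n\,d\xi\le C_F$. Put $A_n(X)=-\delta^{-1}\zeta(LX,\frac12)$. The Cauchy–Schwarz inequality gives

$$
|Z^n_\pm(X,Y)\mp A_n(X)|\le C_FY^{-1/2}.\tag{5.2}
$$

In the original variables, uniformly in $x$,

$$
\|U\nabla\zeta(x,\cdot)\|\le C_F\,\delta^{3/2},\qquad \|\nabla w(x,\cdot)\|\le C_F\,\delta^{-1/2}.\tag{5.3}
$$

**Step 2: the two layers.** By (5.1), every $X$-derivative of $w^n_\pm$ and of $\partial_YZ^n_\pm$ is bounded in $L^\infty_XH^1_{Y,loc}$. Along a subsequence, $w^n_\pm$, $Z^n_\pm$ and $\partial_YZ^n_\pm$ therefore converge locally uniformly, and $\varepsilon\partial_XZ^n_\pm\to0$. By (5.2), $A_n\to A$ locally uniformly and $Z_\pm(X,\infty)=\pm A$. Estimate (5.2) also gives the convergence in the core.

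The functions $w^n_\pm$ and $\partial_YZ^n_\pm$ are bounded in $L^2$. Weak lower semicontinuity on each $I_j$ gives, in the half-plane norms,

$$
\|w_\pm\|_{\mathcal B_1}+\|\partial_YZ_\pm\|_{\mathcal B_2}\le C[K\hat F],\qquad \|w_\pm\|_{\mathcal B_1^\infty}+\|\partial_YZ_\pm\|_{\mathcal B_2^\infty}\le C\sup_\xi K^{3/2}|\hat F| .\tag{5.4}
$$

Let $S_\infty=\sum_\pm(|\hat w_\pm|_1+|\partial_Y\hat Z_\pm|_2)$. By (5.4), $K^{-3/2}S_\infty\in L^1$. It follows that $\hat A\in L^1$. By (2.4) and dominated convergence, it also follows that $Y\partial_YZ_\pm\to0$ uniformly as $Y\to\infty$.

The system (3.1) is invariant under $(\eta,w,\zeta)\mapsto(1-\eta,-w,-\zeta)$. In each layer it therefore reads

$$
U_n\partial_Xw^n=\operatorname{div}_\varepsilon\big(M(\nabla_\varepsilon w^n-2\delta e_2)\big),\qquad U_nw^n+\operatorname{div}_\varepsilon(U_n^2b)=0 .
$$

Here $M$ and $b$ converge locally uniformly, and $\nabla_\varepsilon w^n$ converges weakly. In the limit, with $J=1+Z_Y$ and $b=\frac12(1-J^{-2})$,

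$$
Y\partial_Xw=\partial_Y(w_Y/J),\qquad Yw+\partial_Y(Y^2b)=0,\qquad Z_\pm(X,0)=F_\pm .\tag{5.5}
$$

In particular $\Pi_\pm=\partial_X(Y^2b)+w_Y/J$ depends on $X$ alone.

**Step 3: the pressure law.** Suppose first that $\mu=\infty$. By (5.3),

$$
\|U\partial_X(\zeta/\delta)\|\le C_FL\delta^{1/2}=C_F\,\mu_n^{-1/2}\to0 .
$$

So $A$ is constant. Since $\hat A\in L^1$, we have $A=0$.

Now let $\mu<\infty$. By (3.1), the field $\partial_x(U^2b)+\nu M\nabla W$ is divergence free. In the two layers its second component equals $(\delta^2/L)\Pi^n_\pm$, where $\Pi^n_\pm\to\Pi_\pm$ in distributions.

Let $\chi_0$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Put $\chi(\eta)=\chi_0(\eta/\delta)\chi_0((1-\eta)/\delta)$. Integrating the divergence against $\chi$ gives

$$
\int\chi_0'\,(\Pi^n_--\Pi^n_+)\,dY=\mu_n\partial_X^2\int\chi\,\frac{U^2}{J}\,\partial_X\Big(\frac\zeta\delta\Big)d\eta+\varepsilon\,\partial_X\int\chi\,(M\nabla W)_1\,d\eta .
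$$

By (5.3), the last term is $O(\varepsilon\delta^{-1/2})=O(\delta\mu_n^{1/2})$ in distributions. Replacing $1/J$ by $1$ in the first term costs $O(\mu_nL\delta^2)=O(\varepsilon)$. Moreover, $\zeta/\delta$ is bounded and tends to $-A$, and $\int_0^1U^2=\frac1{30}$. Hence

$$
\Pi_+-\Pi_-=\tfrac{\mu}{30}A''' .\tag{5.6}
$$

**Step 4: identification of the limit.** At almost every frequency, the limit solves (3.10) with

$$
G=(J^{-1}-1)w_Y,\qquad N=Z_Y-\tfrac12(1-J^{-2}).\tag{5.7}
$$

By Proposition 3.3 and Lemma 2.2, this problem has at most one solution satisfying the first bound in (5.4), provided $c_1$ is small. The limit therefore depends only on $F$ and $\mu$, and the whole family converges.

By (5.1), the limit is smooth in $X$. The identities

$$
b=-\int_0^1t\,w(X,tY)\,dt,\qquad J=(1-2b)^{-1/2},\qquad w_Y=J\big(\Pi-\partial_X(Y^2b)\big)
$$

then give smoothness in $Y$, up to $Y=0$, by induction.

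In each layer set $z=Y+Z$, $u=Y/J$ and $v=uZ_X$. This field is divergence free, and (5.5) gives

$$
u_z=1+w,\qquad u_{zz}=w_Y/J,\qquad uu_X+vu_z=-\partial_X(Y^2b).
$$

So the momentum equation in (1.3) holds with $P_\pm'=\Pi_\pm$. Next,

$$
u_\pm-z=-Z_\pm-Y\partial_YZ_\pm/J .
$$

This tends to $\mp A$ as $z\to\infty$, and to $0$ as $|X|\to\infty$. By (5.6), the constants in $P_\pm$ can be chosen so that (1.4) holds.

Finally, the maps $Y\mapsto Y+Z^n_\pm$ and their inverses converge locally uniformly. Thus (1.5) gives the stated convergence of the velocity and the vorticity. ∎

## 6. Proof of Theorem 1.3

Throughout this section $L=\nu^{-1/7}$, $\delta=\nu^{2/7}$ and $\mu=1$. Note that

$$
d_1(\lambda)=2\theta\big(1-(\lambda/\lambda_*)^{7/3}\big).
$$

Its only zero in $\operatorname{Re}\lambda\ge0$ is the simple zero $\lambda_*$.

### 6.1 The upstream displacement

By (5.4) and Lemma 2.2, the terms (5.7) are $O(\alpha^2)$ in both the $\mathcal B$ and the $\mathcal B^\infty$ norms. Since $K^{-3/2}=|\xi|^{-1/2}$ is integrable near $0$, Proposition 3.3 gives

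$$
A(X)=\frac{\alpha}{2\pi i}\int_{i\mathbb R}\frac{\theta\,e^{\lambda X}}{d_1(\lambda)}\Big(\int_0^\infty e^{-\lambda s}(F^0_+-F^0_-)\,ds\Big)d\lambda+O(\alpha^2).
$$

For $X<0$ we close the contour in the right half-plane. The residue at $\lambda_*$ gives (ii).

### 6.2 The spectrum

Write $\phi=U\zeta$, where $\zeta$ is smooth on $[0,1]$. Then (1.7) becomes

$$
\mathcal L\zeta:=\nu(\partial_y^2+\lambda^2)^2(U\zeta)-\lambda(U^2\zeta')'-\lambda^3U^2\zeta=0,\qquad \zeta(0)=\zeta(1)=0 .
$$

Let $\lambda=\sigma+i\xi$ and $E_0=\|\sqrt U\zeta''\|^2+4\|\zeta'\|^2+|\zeta'|_\partial^2$. For smooth $\zeta$ vanishing at the endpoints, the integrations by parts used for (3.7) give

$$
\begin{aligned}
\operatorname{Re}\langle\mathcal L\zeta,\zeta\rangle={}&\sigma\|U\zeta'\|^2+\sigma(3\xi^2-\sigma^2)\|U\zeta\|^2+\nu E_0+\nu\operatorname{Re}(\lambda^4)\|\sqrt U\zeta\|^2\\
&+2\nu(\xi^2-\sigma^2)\big(\|\sqrt U\zeta'\|^2+\|\zeta\|^2\big)+4\nu\sigma\xi\operatorname{Im}\int U'\zeta\bar\zeta' .
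\end{aligned}\tag{6.1}
$$

**Step 1: localization.** Suppose $0\le\sigma\le\frac12$ and $|\xi|\ge3\sigma$. The last term of (6.1) is at least $-\nu(\xi^2\|\zeta\|^2+\|\zeta'\|^2)$, and it is absorbed by the others, which are nonnegative. So there is no eigenvalue in this region.

It remains to consider $\lambda=\Lambda/L$ with $\Lambda$ in a bounded part of the sector $|\xi|\le3\sigma$. There $\sigma\ge|\lambda|/4$ and $\lambda\to0$. We allow the boundary values $\zeta(0)=\zeta(1)=\beta$.

Apply (6.1) to $\zeta-\beta$, using $\mathcal L1=\nu(\lambda^4U-4\lambda^2)-\lambda^3U^2$. With $m^3=|\lambda|/\nu$, every solution of $\mathcal L\zeta=0$ satisfies, for small $\nu$,

$$
Q:=m^3\|U\zeta'\|^2+E_0\le Cm^3|\lambda|^2\big(\|U\zeta\|^2+|\beta|^2\big).\tag{6.2}
$$

Inequality (2.2) gives $\|\zeta'\|^3\le C\|U\zeta'\|E_0$, and hence $m\|\zeta'\|^2\le CQ$. Splitting the integral at $U=1/m$, we obtain

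$$
m^2\Big(\int_0^1|\zeta'|\Big)^2\le CQ .\tag{6.3}
$$

For $m\le1$ this is immediate from $\|\zeta'\|^2\le E_0$. For an eigenfunction, (6.2) and (6.3) imply $|\Lambda|^{7/3}=m|\lambda|^2\ge c>0$.

**Step 2: the limit relation.** Let $\nu_n\to0$ and $\Lambda_n\to\Lambda\ne0$ in the sector. Let $\zeta_n$ be solutions with $\|U\zeta_n\|$ bounded and $\beta_n\to\beta$. Put

$$
Z^n_-(Y)=\zeta_n(\delta Y),\qquad Z^n_+(Y)=-\zeta_n(1-\delta Y),\qquad A_n=-\zeta_n(\tfrac12).
$$

We have $m\simeq\delta^{-1}$ and $Q=O(\delta^{-2})$. So $\zeta_n$ is uniformly bounded by (6.3), and $|Z^n_\pm\mp A_n|\le CY^{-1/2}$, with a constant depending on the sequence.

The functions $U_nZ^n_\pm$ solve regular fourth-order ordinary differential equations whose coefficients converge. A subsequence of $Z^n_\pm$ therefore converges in $C^\infty_{loc}[0,\infty)$. We may also assume $A_n\to A$, and then $\|U\zeta_n\|\to|A|/\sqrt{30}$.

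The limits, with $w_\pm=-(YZ_\pm)''$, solve the differential equations in (3.10) with $\lambda=\Lambda$ and $G=N=0$. Their boundary values are $F_\pm=\mp\beta$.

Now integrate $\mathcal L\zeta_n=0$ over $(0,1)$ and multiply by $L^3=\delta^2/\nu$. In the limit this gives

$$
w_+'(0)-w_-'(0)=\Lambda^3A/30,
$$

which is the last relation in (3.10). By (3.12),

$$
d_1(\Lambda)A=-2\theta\beta .\tag{6.4}
$$

**Step 3: conclusion.** Apply (6.4) to eigenfunctions normalized by $\|U\zeta_n\|=1$. Then $\beta=0$ and $A\ne0$, so $\Lambda=\lambda_*$. Thus, as $\nu\to0$, all eigenvalues with $0\le\operatorname{Re}\Lambda\le2\lambda_*$ approach $\lambda_*$.

It remains to show that such an eigenvalue exists. Suppose that, along a sequence $\nu_n\to0$, a small closed disc centered at $\lambda_*$ contains no eigenvalue $\Lambda$. The problem with $\beta=1$ then has a unique solution $\zeta_{n,\Lambda}$, which is holomorphic in $\Lambda$ on the disc.

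On the boundary circle, $\|U\zeta_{n,\Lambda}\|$ is bounded uniformly in $n$. Otherwise, dividing by this norm would give a limit with $\beta=0$, $A\neq0$ and $d_1(\Lambda)\ne0$, contradicting (6.4). By the maximum principle, $\|U\zeta_{n,\lambda_*}\|$ is bounded as well. Then (6.4) at $\Lambda=\lambda_*$ reads $0=-2\theta$, which is absurd. This proves (i). ∎

## Appendix A. Proof of Lemma 2.1

The first inequality is the Cauchy–Schwarz inequality on each $I_j$.

For the second, we use only that $k$ is nondecreasing and $k/|\xi|$ is nonincreasing in $|\xi|$. Let $a_m$ and $b_n$ be the restrictions of $a$ and $b$ to $I_m$ and $I_n$, and let $k_j=k(2^j)$. It suffices to prove

$$
[k^{-1/2}(a_m*b_n)]\le C\,2^{m/2}\|a_m\|_{L^2}\cdot2^{n/2}k_n^{-1/2}\|b_n\|_{L^2}.
$$

- If $m\le n-2$, the convolution is supported in the blocks $I_j$ with $|j-n|\le1$. Use $\|a_m*b_n\|_{L^2}\le\|a_m\|_{L^1}\|b_n\|_{L^2}$.
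- If $n\le m-2$, it is supported where $|j-m|\le1$. Use $\|a_m*b_n\|_{L^2}\le\|a_m\|_{L^2}\|b_n\|_{L^1}$ and $k_m\ge k_n$.
- If $|m-n|\le1$, it is supported where $j\le n+2$, and it is bounded pointwise by $\|a_m\|_{L^2}\|b_n\|_{L^2}$. Since $2^j/k_j$ is nondecreasing, $\sum_{j\le n+2}2^jk_j^{-1/2}\le C2^nk_n^{-1/2}$. ∎

## Appendix B. Proof of Proposition 3.1

The map $(x,\eta)\mapsto(x,\eta+\zeta)$ is a $C^1$ diffeomorphism from the strip onto $\Omega$, with Jacobian $J$. Define $\psi(x,\eta+\zeta)=\int_0^\eta U$.

Then $\mathbf u=(\psi_y,-\psi_x)$ is the field in (1.5). It is divergence free and belongs to $H^1_{loc}(\overline\Omega)$. It vanishes on the walls, has flux $\frac16$, and tends uniformly to Poiseuille flow.

Write $\tilde\Delta$ for the Laplacian in $(x,y)$. In the new coordinates,

$$
J\,\mathbf u\cdot\nabla_{x,y}=U\partial_x,\qquad J\tilde\Delta=\operatorname{div}(M\nabla\,\cdot\,),
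$$

the second identity being understood weakly. Hence

$$
J\tilde\Delta\psi=-U\zeta_{xx}+\partial_\eta\Big(U\,\frac{1+\zeta_x^2}{J}\Big).
$$

Multiplying by $U/J$ gives

$$
U\tilde\Delta\psi=\partial_\eta\Big(U^2\,\frac{1+\zeta_x^2}{2J^2}\Big)-\partial_x\Big(U^2\,\frac{\zeta_x}{J}\Big)=UU'-\operatorname{div}(U^2b).
$$

So the second equation of (3.1) says exactly that $W=\tilde\Delta\psi$ is the vorticity. The first equation is then the vorticity equation $\mathbf u\cdot\nabla_{x,y}W=\nu\tilde\Delta W$.

Since $\Omega$ is simply connected, this equation is equivalent to the existence of a pressure satisfying (1.1). Smoothness in $\Omega$ follows from interior elliptic regularity. ∎
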